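# Analytic Potentials over Skew-shifts Have No Interval of Zero Lyapunov Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Schrödinger operators whose potential samples an arbitrary real-analytic function on the two-torus along the skew-shift. Unless this function is independent of the fiber variable, we prove that the Lyapunov exponent is positive on a subset of positive measure of every interval, and that the transfer matrix cocycle is analytically conjugate to rotations only for a null set of energies. The results hold for every coupling and every irrational frequency, and they extend to all minimal unipotent affine maps of tori. They rest on a rigidity theorem: the Weyl functions depend analytically on the phase only when the fiber variable is absent.

## 1. Statement of the Results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. In all that follows, $f$ is a strictly ergodic homeomorphism of a compact metric space $X$, with invariant probability $\mu$. We assume that there is a continuous action $R$ of $\mathbb T^2$ on $X$ that is *sheared* by $f$:
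$$f\circ R_{x,y}=R_{x,x+y}\circ f. \tag{1}$$
The examples to keep in mind are:

- the skew-shift $(x,y)\mapsto(x+\alpha,y+x)$ on $\mathbb T^2$, with $\alpha/2\pi$ irrational and $R$ acting by translations;
- the skew-shifts on $\mathbb T^d$, with $R$ translating the last two coordinates.

The Fourier coefficients of $\varphi\in C(X)$ are the continuous functions
$$\varphi_{l,k}(\omega)=\frac1{4\pi^2}\int_{\mathbb T^2}e^{-i(lx+ky)}\varphi(R_{x,y}\omega)\,dx\,dy .$$
We call $\varphi$ *analytic* if $\|\varphi_{l,k}\|_\infty\le Ce^{-c(|l|+|k|)}$ for some $C,c>0$. For the skew-shift on $\mathbb T^2$ this is the usual notion. We say that $\varphi$ *depends on $y$* if $\varphi\circ R_{0,y}\ne\varphi$ for some $y$.

### 1.1. Results for the Lyapunov Exponent

Fix an analytic $V:X\to\mathbb R$, and put
$$(H_\omega\psi)_n=\psi_{n+1}+\psi_{n-1}+V(f^n\omega)\psi_n,\qquad A_E=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}.$$
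Let $\Sigma$ be the common spectrum of the operators $H_\omega$, and let $L(E)$ be the Lyapunov exponent of the cocycle $(f,A_E)$.

**Theorem 1.** *If $V$ depends on $y$, then every nonempty open interval contains a set of positive Lebesgue measure on which $L>0$.*

We say that $(f,A_E)$ is *analytically conjugate to rotations* if $(B\circ f)A_EB^{-1}$ takes values in $\mathrm{SO}(2,\mathbb R)$ for some $B:X\to \mathrm{SL}(2,\mathbb R)$ with analytic entries.

**Theorem 2.** *If $V$ depends on $y$, then the energies $E\in\mathbb R$ for which $(f,A_E)$ is analytically conjugate to rotations form a Lebesgue null set.*

There is no assumption on the size of $V$ and no arithmetic assumption. In particular, either $\Sigma$ is a Cantor set, or $L>0$ on a part of $\Sigma$ of positive measure.

**Corollary 3.** *Let $f(\omega)=U\omega+a$ be a minimal affine map of $\mathbb T^d$ with $U\in\mathrm{SL}(d,\mathbb Z)$ unipotent, and let $V$ be real-analytic on $\mathbb T^d$. If $L=0$ almost everywhere on some interval, then the potentials $n\mapsto V(f^n\omega)$ are quasi-periodic.*

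*Proof.* Such maps are uniquely ergodic [P]. If $U$ is the identity, there is nothing to prove. Otherwise there is $u\in\mathbb Z^d$ such that $w=Uu-u$ is nonzero and fixed by $U$. The action $R_{x,y}\omega=\omega+xu+yw$ satisfies (1). By Theorem 1, $V$ descends to the quotient of $\mathbb T^d$ by the circle in the direction $w$. The induced map is again minimal, affine and unipotent, so we conclude by induction on $d$. ∎

Let us compare these statements with earlier work. Skew-shift potentials are expected to behave like random ones [B2, p. 114]. Avila, Bochi and Damanik [ABD] list three predictions for sufficiently regular functions on $\mathbb T^2$: a positive exponent at almost every energy, localization, and a spectrum that is not a Cantor set. They show that the third fails for generic continuous $V$, and ask about analytic $V$.

At large coupling, positivity goes back to Herman [H] for the cosine and to Bourgain, Goldstein and Schlag [BGS] for general analytic functions. Krüger [K2] found intervals in the spectrum in that regime. For the cosine at small coupling, Bourgain [B1] obtained positivity on part of the spectrum, for special frequencies depending on the coupling. See also [K1] for high-dimensional skew-shifts, and [HLS]. Localization at all couplings was recently proved for the tangent [SW] and for monotone functions with a jump [JSY], by arguments that use the singularity. The smooth problem is described as out of reach in [DS].

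Theorem 1 is a form of the first prediction that holds for all analytic functions of both variables. Corollary 3 is a case of the Kotani–Last principle that absolutely continuous spectrum forces almost periodicity. That principle is false in general [A, VY].

*Remark 1.* These results fall short of the full predictions. We do not prove that $L>0$ almost everywhere, and we do not decide whether $\Sigma$ can be a Cantor set. For analytic one-frequency potentials, almost every energy of zero exponent is analytically conjugate to rotations [AK, AFK]. By Theorem 2, the same assertion for the skew-shift would give positivity almost everywhere.

### 1.2. Results for the Weyl Functions

Let $H_\omega^+$ and $H_\omega^-$ be the restrictions of $H_\omega$ to $n\ge0$ and $n\le-1$. Define
$$m_+(E,\omega)=\langle\delta_0,(H^+_\omega-E)^{-1}\delta_0\rangle,\qquad m_-(E,\omega)=\langle\delta_{-1},(H^-_\omega-E)^{-1}\delta_{-1}\rangle .$$
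These are holomorphic $C(X)$-valued functions on $\widehat{\mathbb C}\setminus[-\rho,\rho]$, where $\rho=2+\|V\|_\infty$, and they vanish at infinity. Both $m=m_+$ and $m=1/m_-$ solve
$$m\circ f+1/m=V-E. \tag{2}$$
They describe the stable and unstable directions of $(f,A_E)$. Over a translation these directions are analytic. A shear changes the picture.

**Theorem 4.** *Suppose that each of $m_+(E,\cdot)$ and $m_-(E,\cdot)$ is analytic for all $E$ in some nonempty open subset of $\mathbb C\setminus\mathbb R$. Then $V$ does not depend on $y$.*

**Theorem 5.** *If $L=0$ almost everywhere on a nonempty open interval $I$, then $m_\pm(E,\cdot)$ are analytic for every $E\in\mathbb C\setminus\mathbb R$.*

*Proof of Theorem 1.* Combine Theorems 5 and 4. ∎

The proofs use several known ideas. Kotani theory [Ko, S] continues $m_+$ through $I$. Complex phases have been a standard tool since [H]. The linear model for Theorem 5 is the cohomological equation over the skew-shift, which can be solved by summing either forward or backward; the difference between the two sums is the obstruction studied by Katok and by Flaminio and Forni [FF]. We complexify the variable $x$, which makes the dynamics contract the positive vertical modes and expand the negative ones, as in the theory of $q$-difference equations.

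## 2. Proof of the Regularity Theorem

Here we prove Theorem 5. In §2.2 we show that the continuation of $m_+$ through $I$ satisfies a Gevrey estimate. In §2.3 we truncate it to get almost-invariant sections at complex phases. These are corrected to invariant sections in §§2.4 and 2.5. In §2.6 we identify the corrected sections with $m_+$.

### 2.1. Preliminaries

By (1),
$$(\varphi\circ f)_{l+k,k}=\varphi_{l,k}\circ f. \tag{3}$$
For $\sigma,h\ge0$ let
$$\|\varphi\|_{\sigma,h}=\sum_{l,k}\|\varphi_{l,k}\|_\infty\, e^{\sigma|l|+h|k|}.$$
These norms are submultiplicative and log-convex in $(\sigma,h)$, and $\|\varphi\circ f\|_{\sigma,h}\le\|\varphi\|_{\sigma,h+\sigma}$. If $\|\varphi\|_{\sigma,h}<\infty$, the Fourier series defines $\varphi\circ R_{x,y}$ for complex $x,y$ with $|\operatorname{Im}x|\le\sigma$ and $|\operatorname{Im}y|\le h$. Conversely, a bounded holomorphic extension to such a strip gives exponential decay of the coefficients. Hence analyticity is preserved by composition with a function holomorphic near the range.

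The measure $\mu$ is $R$-invariant. Indeed, $R_{0,y}$ commutes with $f$, so it preserves $\mu$ by unique ergodicity. Then (1) shows that $(R_{x,0})_*\mu$ is $f$-invariant. Thus $\int\varphi_{l,k}\,d\mu=0$ for $(l,k)\neq(0,0)$.

We will also use the following consequence of unique ergodicity. If $\mathcal K\subset C(X)$ is a compact set of functions of mean zero and $\varepsilon>0$, then
$$\Big\|\sum_{j=0}^{n-1}\varphi\circ f^{\pm j}\Big\|_\infty\le\varepsilon n+C_\varepsilon\qquad(\varphi\in\mathcal K,\ n\ge1). \tag{4}$$

**Lemma 1.** *Let $\varphi$ be a holomorphic map from a domain $D\subset\widehat{\mathbb C}$ to $C(X)$, and let $w\ge0$ be a function on $\mathbb Z^2$. Suppose that $\|\varphi_{l,k}(E)\|_\infty\le Ce^{-w(l,k)}$ on some disk in $D$. Then on each compact subset of $D$ we have $\|\varphi_{l,k}(E)\|_\infty\le C'e^{-\kappa w(l,k)}$ for some $C',\kappa>0$.*

*Proof.* The coefficients are holomorphic in $E$, and they are locally bounded uniformly in $(l,k)$. Apply the three circles theorem along finitely many chains of disks. ∎

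### 2.2. Gevrey Regularity up to the Real Axis

Assume from now until §2.6 that $L=0$ almost everywhere on $I$. Let $\mathbb C_\pm$ be the open upper and lower half-planes, and put $\mathcal D=\mathbb C_+\cup I\cup\mathbb C_-$. The next lemma is standard, and its proof is recalled in the Appendix.

**Lemma 2.** *There is a holomorphic map $m:\mathcal D\to C(X)$, with $\operatorname{Im}m>0$, that equals $m_+$ on $\mathbb C_+$ and $1/m_-$ on $\mathbb C_-$.*

Equation (2) holds throughout $\mathcal D$. Let $g=\log m$, with $0<\operatorname{Im}g<\pi$.

**Lemma 3.** *For each compact $K\subset\mathcal D$ there are $b,C>0$ such that*
$$\|g_{l,k}(E)\|_\infty\le Ce^{-b(\sqrt{|l|}+|k|)}\qquad(E\in K). \tag{5}$$

*Proof.* Choose $a>0$ with $M=\|V\|_{a,a}<\infty$. By Lemma 1, it suffices to treat a bounded disk on which $\operatorname{Im}E\ge M+2$. Put
$$m^{(0)}=0,\qquad m^{(n+1)}=\frac1{V-E-m^{(n)}\circ f}.$$
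The function $m^{(n)}(R_{x,y}\omega)$ involves only the values $V(R_{x,y+jx}f^j\omega)$ with $0\le j<n$. For $|\operatorname{Im}x|\le a/2n$ and $|\operatorname{Im}y|\le a/2$, all the denominators have imaginary part at most $-2$. So for $n\ge1$ the function is holomorphic there, has modulus at most $1/2$, and takes values in a fixed compact subset of $\mathbb C_+$.

On $X$ we have $m^{(n+1)}-m=m^{(n+1)}m\cdot(m^{(n)}-m)\circ f$, whence $\|\log m^{(n)}-g\|_\infty\le C4^{-n}$. Therefore
$$\|g_{l,k}\|_\infty\le C4^{-n}+Ce^{-a|l|/2n-a|k|/2}.$$
Taking $n=\lceil\sqrt{|l|}+|k|\rceil$ gives (5). ∎

### 2.3. Almost-Invariant Sections at Complex Phases

Fix a nonempty open interval $J$ with compact closure in $I$, and let $K=\overline J+i[0,1]$. Take $b$ as in (5), small enough that $\|V\|_{b,b}<\infty$, and put $h=b/4$. Choose $c_1,c_2>0$ with $c_1\le1/\operatorname{Im}m\le c_2$ on $K\times X$, and let $\Lambda=16c_2$.

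For small $t>0$ and either choice of sign, define
$$\mathcal U_t^\pm=\Big\{(E,\zeta)\in\mathbb C^2:\ \operatorname{Re}E\in J,\ \ \frac t2<\Lambda\operatorname{Im}E<2t,\ \ \frac t2<\pm\operatorname{Im}\zeta<2t\Big\}.$$
All estimates below are uniform on $\mathcal U^\pm_t$, and constants do not depend on $t$.

For $u\in C(X)$, let $u_k$ be its $k$-th Fourier coefficient with respect to $R_{0,y}$ alone. Let $\mathcal B$ be the Banach algebra with norm
$$|u|_{\mathcal B}=\sum_k\|u_k\|_\infty e^{h|k|}.$$
For $|\operatorname{Im}\zeta|\le h$, define a continuous homomorphism $S_\zeta:\mathcal B\to C(X)$ by
$$S_\zeta u=u\circ R_{0,\zeta}\circ f=\sum_ke^{ik\zeta}\,u_k\circ f .$$
Write $\varphi^\zeta=\varphi\circ R_{\zeta,0}$. By (1), $(\varphi\circ f)^\zeta=S_\zeta\varphi^\zeta$. So the complexification of (2) is
$$S_\zeta u+1/u=V^\zeta-E. \tag{6}$$

Truncate $g$ by setting
$$q=q_t=\sum_{|l|\le N_t}\sum_kg_{l,k},\qquad N_t=(b/8t)^2 .$$
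For $|l|\le N_t$ we have $4t|l|\le \frac b2\sqrt{|l|}$. Hence (5) gives
$$\|q\|_{4t,3h}\le C,\qquad\|q-g\|_{0,3h}\le Ce^{-b^2/16t}. \tag{7}$$
Let $p=p_t=\exp(q^\zeta)$. Both $p$ and $1/p$ are bounded in $\mathcal B$.

**Lemma 4.** *On $\mathcal U_t^\pm$ the following hold.*

(a) *The error $\epsilon=V^\zeta-E-S_\zeta p-1/p$ satisfies $|\epsilon|_{\mathcal B}\le Ce^{-b^2/32t}$.*

(b) *If $\zeta=is$ with $s$ real, then $|q^\zeta-g+sg'|_{\mathcal B}\le Ct^2$, where $g'=\sum_{l,k} l\,g_{l,k}$.*

(c) *If $t<t'<4t$, then $|q_t^\zeta-q_{t'}^\zeta|_{\mathcal B}\le Ce^{-b^2/64t}$.*

*Proof.* Let $F=V-E-e^q\circ f-e^{-q}$, so that $\epsilon=F^\zeta$. By (7), $\|F\|_{4t,h}\le C$. By (2) and (7), $\|F\|_{0,h}\le Ce^{-b^2/16t}$. Log-convexity gives $\|F\|_{2t,h}\le Ce^{-b^2/32t}$, and (a) follows.

For (b), use (5) and $|e^{-ls}-1+ls|\le l^2s^2e^{|ls|}$; the terms with $|l|>N_t$ are exponentially small in $1/t$. For (c), only the terms with $N_{t'}<|l|\le N_t$ contribute, and for them $|e^{il\zeta}|\le e^{b\sqrt{|l|}/4}$. ∎

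### 2.4. The Linearized Equation

**Lemma 5.** *Let $(E,\zeta)\in\mathcal U_t^\pm$, with $t$ small. For every $F\in\mathcal B$, the equation*
$$z-p^2S_\zeta z=F \tag{8}$$
*has a unique solution $z=\mathcal GF$ in $\mathcal B$, and $\|\mathcal G\|\le e^{o(1/t)}$ as $t\to0$. If $F$ depends holomorphically on $(E,\zeta)$, then so does $\mathcal GF$.*

*Proof.* For real $x$, composition with $R_{x,0}$ is an isometric automorphism of $\mathcal B$ that carries the data at $\zeta$ to the data at $\zeta+x$. So in the estimates we may assume $\zeta=is$. We take $s>0$; for $s<0$, exchange the roles of $k$ and $-k$.

Write $S=S_\zeta$ and $\theta=2q^\zeta$, so that $p^2=e^\theta$. On functions of vertical frequency $k$, the operator $S$ is $e^{-ks}$ times an invertible isometry.

*Step 1: Removing the vertical dependence of $\theta$.* Define $\chi=\sum_{k\ne0}\chi_k$ by
$$\chi_k=\sum_{n\ge0}S^n\theta_k\quad(k>0),\qquad\chi_k=-\sum_{n\ge1}S^{-n}\theta_k\quad(k<0).$$
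Then $\chi-S\chi=\theta-\theta_0$. We claim that
$$|\chi|_{\mathcal B}=o(1/t). \tag{9}$$
The linear map $\theta\mapsto\chi$ has norm at most $C/t$ on $\mathcal B$. By Lemma 4(b), we may thus replace $\theta$ by $2g$ at a cost of $O(1)$. By (5), the frequencies $|k|>k_0$ contribute at most $\varepsilon/t$ if $k_0$ is large.

For each remaining $k\ne0$, the functions $g_k(E)$, $E\in K$, form a compact set and have mean zero. Summation by parts and (4) give
$$\Big\|\sum_{n\ge0}e^{-n|k|s}\,g_k\circ f^{\pm n}\Big\|_\infty=o(1/s).$$
This proves (9). The substitution $z=e^\chi w$ turns (8) into
$$w-e^{\theta_0}Sw=e^{-\chi}F, \tag{10}$$
in which the vertical frequencies are decoupled.

*Step 2: Birkhoff sums of $\theta_0$.* Put $\Theta_n=\sum_{j=0}^{n-1}\theta_0\circ f^j$. We claim that, for some $\gamma>0$,
$$-C-ns/2\le\operatorname{Re}\Theta_n\le C-\gamma tn. \tag{11}$$
Let $\eta=\operatorname{Im}E$. The imaginary part of (2) reads $\operatorname{Im}m=|m|^2(\eta+\operatorname{Im}m\circ f)$. Thus
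$$2\operatorname{Re}g=\log\operatorname{Im}m-\log\operatorname{Im}m\circ f-\beta,\qquad\beta=\log\Big(1+\frac\eta{\operatorname{Im}m\circ f}\Big).$$
With $\gamma=c_1/8\Lambda$ and $t$ small, we have $2\gamma t\le\beta\le t/8$.

Averaging over $R_{0,y}$ commutes with composition by $f$. So the $n$-th Birkhoff sum of $2\operatorname{Re}g_0$ lies between $-C-nt/8$ and $C-2\gamma tn$. By Lemma 4(b),
$$\theta_0=2g_0-2sg'_0+O(t^2).$$
Since $g_0'$ has mean zero, (4) shows that the last two terms contribute at most $C+\min(\gamma,1/8)\,tn$ to the Birkhoff sum when $t$ is small. As $t/4\le s/2$, we obtain (11).

*Step 3: Solving (10).* Let $Q=e^{\theta_0}S$, acting on functions of vertical frequency $k$ with the supremum norm. By (11),
$$\|Q^n\|\le Ce^{-\gamma tn}\quad(k\ge0),\qquad\|Q^{-n}\|\le Ce^{-ns/2}\quad(k\le-1).$$
So $1-Q$ is invertible, with inverse $\sum_{n\ge0}Q^n$ in the first case and $-\sum_{n\ge1}Q^{-n}$ in the second. The inverse has norm at most $C/t$ for every $k$. This gives existence and uniqueness, together with
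$$\|\mathcal G\|\le Ct^{-1}e^{2|\chi|_{\mathcal B}}=e^{o(1/t)}.$$
Finally, the series defining $\chi$ and $w$ make sense for general $\zeta$. They converge locally uniformly in $\mathcal U_t^\pm$ and their terms are holomorphic. ∎

### 2.5. Invariant Sections

**Lemma 6.** *For small $t$ and $(E,\zeta)\in\mathcal U^\pm_t$, equation (6) has a unique solution $u\in\mathcal B$ with $|u-p|_{\mathcal B}\le e^{-b^2/250t}$. It is holomorphic in $(E,\zeta)$, and*
$$|u-p|_{\mathcal B}\le e^{-b^2/40t}.$$

*Proof.* Put $u=p+z$. Since
$$\frac1{p+z}-\frac1p=-\frac z{p^2}+\frac{z^2}{p^2(p+z)},$$
equation (6) is equivalent to
$$z=\mathcal G\Big(\frac{z^2}{p+z}-p^2\epsilon\Big). \tag{12}$$
For small $t$, Lemma 5 gives $\|\mathcal G\|\le e^{b^2/500t}$. On the ball of radius $e^{-b^2/250t}$, the right side of (12) has Lipschitz constant at most $Ce^{-b^2/500t}$. By Lemma 4(a), its value at $z=0$ has norm at most $Ce^{b^2/500t-b^2/32t}$. The contraction principle gives existence, uniqueness and the bound. The iterates starting from $0$ are holomorphic and converge uniformly. ∎

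Define
$$v=q^\zeta+\log\big(1+(u-p)/p\big).$$
Then $e^v=u$, and
$$|v|_{\mathcal B}\le C,\qquad|v-q^\zeta|_{\mathcal B}\le Ce^{-b^2/40t}. \tag{13}$$
Uniqueness has two consequences. First, for real $x$,
$$v(E,\zeta+x)=v(E,\zeta)\circ R_{x,0}. \tag{14}$$
Second, $v$ does not depend on $t$. Indeed, suppose that $t<t'$ and that $\mathcal U_t^\pm$ meets $\mathcal U_{t'}^\pm$, so that $t'<4t$. On the intersection, Lemmas 4(c) and 6 give
$$|u_{t'}-p_t|_{\mathcal B}\le e^{-b^2/160t}+Ce^{-b^2/64t}\le e^{-b^2/250t}.$$
Hence $u_{t'}=u_t$. The logarithms $v_{t'}$ and $v_t$ are close, so they agree as well.

### 2.6. Completion of the Proof of Theorem 5

Fix $(l,k)$ and a sign. By (14), the holomorphic function $e^{-il\zeta}v_{l,k}(E,\zeta)$ is invariant under real translations of $\zeta$. It is therefore a function $c^\pm_{l,k}(E)$ of $E$ alone.

If the projections of $\mathcal U^\pm_t$ and $\mathcal U^\pm_{t'}$ to the $E$-plane meet, then so do their projections to the $\zeta$-plane. Since $v$ does not depend on $t$, we obtain a single holomorphic function $c^\pm_{l,k}$ on a rectangle $J+i(0,\eta_0)$. Here $\eta_0$ is independent of $(l,k)$.

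Take $t=\Lambda\operatorname{Im}E$ and $\zeta=\pm it$. Once $N_t\ge|l|$, we have $(q^\zeta)_{l,k}=e^{il\zeta}g_{l,k}$. So (13) gives
$$\|c^\pm_{l,k}(E)-g_{l,k}(E)\|_\infty\le Ce^{|l|t}e^{-b^2/40t}.$$
The right side tends to $0$ as $\operatorname{Im}E\to0$. By the reflection principle and the identity theorem, $c^\pm_{l,k}=g_{l,k}$ on the whole rectangle.

Now restrict $E$ to a closed disk inside the rectangle, so that $t$ is bounded below. Choose the sign opposite to that of $l$. The first bound in (13) yields
$$\|g_{l,k}(E)\|_\infty=e^{-|l|t}\|v_{l,k}\|_\infty\le Ce^{-t|l|-h|k|}.$$
By Lemma 1, $g(E,\cdot)$ is analytic for every $E\in\mathcal D$. We have $m_+=e^g$ on $\mathbb C_+$ and $m_-=e^{-g}$ on $\mathbb C_-$. The other two cases follow by complex conjugation. ∎

## 3. Proof of the Rigidity Theorems

### 3.1. Proof of Theorem 4

The idea is that the shear converts analyticity in $x$ into analyticity in arbitrarily wide strips in $y$. The resulting bounds are too good for an operator with a large potential.

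*Step 1: Iterating the Green matrix.* By Baire's theorem, each of $m_\pm$ has Fourier coefficients that decay exponentially, uniformly on some disk. By Lemma 1, the same holds on the circle $|E|=\rho+1$. Since $m_\pm$ vanish at infinity, the Schwarz lemma provides $\sigma>0$ and $r>\rho+1$ such that
$$\|m_\pm(E)\|_{\sigma,0}\le1/2\qquad\text{for }|E|=r.$$
Consider
$$\mathbf M=\frac1{1-m_+m_-}\begin{pmatrix}m_+\\-1\end{pmatrix}\begin{pmatrix}1&-m_-\end{pmatrix}.$$
Its upper left entry is the Green function
$$G(E,\omega)=\langle\delta_0,(H_\omega-E)^{-1}\delta_0\rangle=-\sum_{j\ge0}W_j(\omega)E^{-j-1},\qquad W_j(\omega)=\langle\delta_0,H_\omega^j\delta_0\rangle,$$
and its lower right entry is $G\circ f^{-1}$. By (2),
$$A_E\begin{pmatrix}m_+\\-1\end{pmatrix}=-m_+\begin{pmatrix}m_+\circ f\\-1\end{pmatrix},\qquad A_E\begin{pmatrix}1\\-m_-\end{pmatrix}=-\frac1{m_-\circ f}\begin{pmatrix}1\\-m_-\circ f\end{pmatrix}.$$
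Thus $A_E\mathbf MA_E^{\mathsf T}$ is a scalar multiple of $\mathbf M\circ f$. Both matrices have lower right entry $G\neq0$, so
$$\mathbf M\circ f=A_E\,\mathbf M\,A_E^{\mathsf T}. \tag{15}$$

Let $a_n$ be the supremum of $1$ and of the norms $\|\cdot\|_{\sigma,0}$ of the entries of $\mathbf M(E)\circ f^n$, over $|E|=r$. Then $a_0<\infty$. Cauchy's formula and (15) give
$$\|W_j\circ f^n\|_{\sigma,0}\le r^{j+1}a_n,\qquad a_{n+1}\le\big(r+2+\|V\circ f^n\|_{\sigma,0}\big)^2a_n. \tag{16}$$
Since $W_1=V$, it follows that $a_{n+1}\le Ca_n^3$. So every $a_n$ is finite, and
$$\log a_n\le C3^n. \tag{17}$$

*Step 2: Passing to complex $y$.* We have $|l|+|l+nk|\ge n|k|$. By (3), (16) and the Cauchy–Schwarz inequality,
$$\|W_j\|_{0,\sigma n/2}\le\|W_j\|_{\sigma,0}^{1/2}\,\|W_j\circ f^n\|_{\sigma,0}^{1/2}\le r^{j+1}(a_0a_n)^{1/2}. \tag{18}$$
In particular, $V$ is entire in $y$. Put
$$M_n=\max\{|V(R_{0,y}\omega)|:\ \omega\in X,\ |\operatorname{Im}y|\le\sigma n/2\}.$$
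We claim that
$$M_n\le C(1+\log a_n). \tag{19}$$

Let $(\omega,y)$ realize the maximum $M=M_n$. By analytic continuation,
$$W_j(R_{0,y}\omega)=\langle\delta_0,(D+\Delta)^j\delta_0\rangle,$$
where $\Delta$ is the free operator and $D$ is diagonal with entries $V(R_{0,y}f^i\omega)$. Here $\|\Delta\|=2$ and $\|D\|=|\langle\delta_0,D\delta_0\rangle|=M$. Expanding the power, with $j=\lfloor M/5\rfloor$, we get
$$|W_j(R_{0,y}\omega)|\ge2M^j-(M+2)^j\ge(2-e^{2/5})M^j\ge M^j/2.$$
Comparison with (18) gives $(M/r)^j\le2r(a_0a_n)^{1/2}$. So either $M\le er$, or $j\le\log(2r)+\frac12\log(a_0a_n)$. This proves (19).

*Step 3: Two applications of (19).* Cauchy's estimate gives
$$\|V_k\|_\infty\le M_ne^{-\sigma n|k|/2}\qquad\text{for all }n. \tag{20}$$
By (17) and (19), $M_n\le C3^n$. So (20) shows that $V_k=0$ for $|k|>k_0:=2\sigma^{-1}\log3$.

But then $\|V\circ f^n\|_{\sigma,0}\le Ce^{\sigma k_0n}$, and (16) improves (17) to $\log a_n\le C(1+n^2)$. Now (19) gives $M_n\le C(1+n^2)$, and (20) shows that $V_k=0$ for every $k\ne0$. ∎

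### 3.2. Proof of Theorem 2

We first check that invariant sections are almost always unique.

**Lemma 7.** *There are only countably many $E\in\mathbb R$ such that $(f,A_E)$ is continuously conjugate to rotations and (2) has two distinct measurable solutions with values in $\mathbb C_+$, modulo null sets.*

*Proof.* Let $E$ be such an energy. Solutions of (2) correspond, by $m\mapsto-\overline m$, to invariant sections for the Möbius action of $A_E$ on $\mathbb C_+$. After the conjugacy, we thus have a cocycle of rotations with a measurable invariant section that differs from $i$, almost everywhere by ergodicity.

The geodesic through $i$ and this section ends at two orthogonal invariant line fields. Choose a measurable oriented orthonormal frame along them and undo the conjugacy. We obtain two uniformly bounded real solutions $a(\omega)$, $b(\omega)$ of $H_\omega\psi=E\psi$ with Wronskian $1$. Shifting them by one site gives $a(f\omega)$, $b(f\omega)$ up to a common sign.

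Let $\psi,\psi'$ be constant linear combinations of such pairs, at energies $E,E'$. Put $w_n=\psi_{n+1}\psi'_n-\psi_n\psi'_{n+1}$ and
$$[\psi,\psi']=\int\psi_0\psi_0'(w_0+w_{-1})\,d\mu=\int\Big(\psi_0(\psi_1-\psi_{-1})\,\psi_0'^{\,2}-\psi_0^2\,\psi_0'(\psi'_1-\psi'_{-1})\Big)d\mu .$$
Since $w_0-w_{-1}=(E-E')\psi_0\psi_0'$, invariance of $\mu$ gives
$$(E-E')[\psi,\psi']=\int(w_0^2-w_{-1}^2)\,d\mu=0 .$$
At a single energy, $[a,b+\tau a]=2\int a_0(b_0+\tau a_0)\,d\mu$ is nonzero for a suitable $\tau\in\mathbb R$.

The second expression for $[\psi,\psi']$ is the scalar product in $L^2(\mu)^2$ of a vector determined by $\psi$ with a vector determined by $\psi'$. So the energies in question index a biorthogonal system in a separable Hilbert space. Such a system is countable. ∎

*Proof of Theorem 2.* Suppose that the set $Y$ of energies in the statement has positive outer measure. For $E\in Y$ we have $L(E)=0$, and the conjugacy gives an analytic solution of (2) with values in $\mathbb C_+$. By Kotani's theorem (see the Appendix) and Lemma 7, for almost every $E\in Y$ this solution coincides $\mu$-almost everywhere with $m_+(E+i0,\cdot)$ and with $1/\overline{m_-(E+i0,\cdot)}$.

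Let $\varphi=(m_+-i)/(m_++i)$, which is bounded by $1$ for $E\in\mathbb C_+$. For some integer $j$, the measurable set $Y_j$ of real $E$ such that
$$\|\varphi_{l,k}(E+i0)\|_{L^\infty(\mu)}\le je^{-(|l|+|k|)/j}\qquad\text{for all }l,k$$
has positive measure. Let $\kappa(E)>0$ be the harmonic measure of $Y_j$ seen from $E\in\mathbb C_+$. Fubini's theorem and the Poisson–Jensen inequality give, for $\mu$-almost every $\omega$,
$$|\varphi_{l,k}(E,\omega)|\le\big(je^{-(|l|+|k|)/j}\big)^{\kappa(E)}\qquad(E\in\mathbb C_+).$$
By continuity, this holds for every $\omega$. So $\varphi(E,\cdot)$, and with it $m_+(E,\cdot)$, is analytic for all $E\in\mathbb C_+$. The same argument applies to $m_-$. By Theorem 4, $V$ does not depend on $y$. ∎

## Appendix. Analytic Continuation via Kotani Theory

We use the following form of Kotani's theorem [Ko, S]. *For $\mu$-almost every $\omega$ and Lebesgue almost every $E\in\mathbb R$ with $L(E)=0$, the boundary values $m_\pm(E+i0,\omega)$ exist, lie in $\mathbb C_+$, and satisfy*
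$$m_+(E+i0,\omega)=1/\overline{m_-(E+i0,\omega)}.$$

*Proof of Lemma 2.* Fix such an $\omega$. The Herglotz functions $F_1=-1/m_+$ and $F_2=m_-$ satisfy $F_1=-\overline{F_2}$ almost everywhere on $I$. So the bounded harmonic function $\arg(F_1+F_2)$ has boundary value $\pi/2$ almost everywhere on $I$. By reflection, $F_1+F_2$ continues through $I$, where it is purely imaginary and nonzero. Its representing measure therefore has a positive analytic density on $I$.

This measure is the sum of those of $F_1$ and $F_2$. The latter are thus absolutely continuous on $I$, and their densities are equal there, hence positive and analytic. It follows that $F_1$ and $F_2$ continue through $I$. Then $m_+$ on $\mathbb C_+$ and $1/m_-$ on $\mathbb C_-$ glue to a holomorphic map $m(\cdot,\omega):\mathcal D\to\mathbb C_+$.

The set of these $\omega$ is dense, by minimality. The values $m(i,\omega)$ lie in a compact subset of $\mathbb C_+$, so by the Schwarz–Pick lemma the maps $m(\cdot,\omega)$ send each compact subset of $\mathcal D$ into a fixed compact subset of $\mathbb C_+$. Off the real axis they depend continuously on $\omega$. Vitali's theorem now shows that the continuation exists for every $\omega$ and is jointly continuous in $(E,\omega)$. ∎

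## References

[A] A. Avila, On the Kotani–Last and Schrödinger conjectures, *J. Amer. Math. Soc.* 28 (2015).

[ABD] A. Avila, J. Bochi, D. Damanik, Cantor spectrum for Schrödinger operators with potentials arising from generalized skew-shifts, *Duke Math. J.* 146 (2009).

[AFK] A. Avila, B. Fayad, R. Krikorian, A KAM scheme for SL(2,R) cocycles with Liouvillean frequencies, *Geom. Funct. Anal.* 21 (2011).

[AK] A. Avila, R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schrödinger cocycles, *Ann. of Math.* 164 (2006).

[B1] J. Bourgain, On the spectrum of lattice Schrödinger operators with deterministic potential, I and II, *J. Anal. Math.* 87 and 88 (2002).

[B2] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Princeton University Press, 2005.

[BGS] J. Bourgain, M. Goldstein, W. Schlag, Anderson localization for Schrödinger operators on Z with potentials given by the skew-shift, *Comm. Math. Phys.* 220 (2001).

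[DS] D. Damanik, N. Strungaru, Pseudorandomness and diffraction, arXiv:2608.28917.

[FF] L. Flaminio, G. Forni, Equidistribution of nilflows and applications to theta sums, *Ergodic Theory Dynam. Systems* 26 (2006).

[H] M. Herman, Une méthode pour minorer les exposants de Lyapounov et quelques exemples montrant le caractère local d'un théorème d'Arnold et de Moser sur le tore de dimension 2, *Comment. Math. Helv.* 58 (1983).

[HLS] R. Han, M. Lemm, W. Schlag, Weyl sums and the Lyapunov exponent for the skew-shift Schrödinger cocycle, arXiv:1807.00233.

[JSY] W. Jian, Y. Shi, D. Yan, All coupling localization for quadratic skew-shift Schrödinger operators, arXiv:2612.36474.

[Ko] S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators, in *Stochastic Analysis*, North-Holland, 1984.

[K1] H. Krüger, Multiscale analysis for ergodic Schrödinger operators and positivity of Lyapunov exponents, *J. Anal. Math.* 115 (2011).

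[K2] H. Krüger, The spectrum of skew-shift Schrödinger operators contains intervals, *J. Funct. Anal.* 262 (2012).

[P] W. Parry, Ergodic properties of affine transformations and flows on nilmanifolds, *Amer. J. Math.* 91 (1969).

[SW] Y. Shi, L. Wen, All coupling Anderson localization in the quantum kicked rotor model, arXiv:2611.18320.

[S] B. Simon, Kotani theory for one dimensional stochastic Jacobi matrices, *Comm. Math. Phys.* 89 (1983).

[VY] A. Volberg, P. Yuditskii, Kotani–Last problem and Hardy spaces on surfaces of Widom type, *Invent. Math.* 197 (2014).
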